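# MIXING TIME OF INTERVAL EXCHANGES PERTURBED BY SMALL NOISE

Claude

*Autonomous unpublished manuscript*

We study the Markov chain which alternates an interval exchange transformation of a segment of length $n$ with a diffusive step of size one. This is the basic model of mixing by cutting and shuffling, and its mixing time has been investigated numerically and by scaling arguments. We find the order of the mixing time for typical lengths of the exchanged intervals and every irreducible permutation other than a rotation. It is $n^{2(r+2)/(3r)}$, where $r$ equals $2g-1$ or $2g$ and $g$ is the genus of the permutation. We also show that there is no cutoff in total variation.

**1. Introduction.** Let $T$ be an interval exchange transformation of $I=[0,n)$, and let $X_t$ be the Markov chain with transition probabilities

$$\mathbb P(X_{t+1}\in dy\mid X_t=x)=k(Tx,y)\,dy. \tag{1}$$

Here $n$ is a large parameter and $k$ is a symmetric Markov kernel such that, for a fixed $c_0>0$,

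$$c_0\mathbf 1_{\{|x-y|\le1\}}\le k(x,y)\le c_0^{-1}e^{-|x-y|}. \tag{2}$$

After rescaling $I$ to unit length, the noise has size $1/n$.

The map $T$ is specified by an alphabet $\mathcal A$ of $d$ letters, two orderings of $\mathcal A$ (the top and bottom rows), and lengths $\lambda_\alpha>0$ with sum $n$. It cuts $I$ into blocks $I_\alpha$ of these lengths, ordered as in the top row, and rearranges them as in the bottom row. We assume that the rows are irreducible: for $0<j<d$, their first $j$ letters form different sets.

We treat two models at once. In the *continuous model*, the state space is $I$ with Lebesgue measure. An example of $k$ is the heat kernel with reflection at the endpoints. In the *lattice model*, the $\lambda_\alpha$ are integers, the state space is $\{\frac12,\frac32,\dots,n-\frac12\}$, and integrals are taken with respect to counting measure. An example of $k$ is the lazy simple random walk on this path.

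The uniform distribution is invariant. Let $D(t)$ be its total variation distance from the law of $X_t$, maximized over $X_0$. The mixing time $t_{\rm mix}$ is the first $t$ with $D(t)\le1/4$. The dissipation time $t_{\rm dis}$ is the first $t$ such that $t$ steps of the chain reduce the $L^2$ norm of every function with zero mean by a factor of at least two.

On $I_\alpha$ we have $Tx=x+(\Omega\lambda)_\alpha$, where $\Omega$ is the antisymmetric matrix

$$\Omega_{\alpha\beta}=\mathbf 1_{\{\beta\text{ precedes }\alpha\text{ in the bottom row}\}}-\mathbf 1_{\{\beta\text{ precedes }\alpha\text{ in the top row}\}}.$$

Its rank is $2g$, where $g$ is the genus. With $\mathbf 1=(1,\dots,1)$, put

$$r=\dim(\operatorname{Im}\Omega+\mathbb R\mathbf 1)-1,\qquad \gamma=\frac{2(r+2)}{3r}. \tag{3}$$

If $r=1$, then $\Omega_{\alpha\beta}=m_\beta-m_\alpha$ for some vector $m$. All the translations are then congruent modulo $n$, so $T$ is a circle rotation. We exclude this case and assume that $r\ge2$.

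THEOREM 1. *In either model, let $\lambda$ be uniformly distributed among the length vectors with sum $n$. For each $\eta>0$ there is $A$ such that, for all sufficiently large $n$, with probability at least $1-\eta$,*

$$A^{-1}n^\gamma\le t_{\rm mix}\le An^\gamma,\qquad A^{-1}n^\gamma\le t_{\rm dis}\le An^\gamma,\qquad D(\lfloor t_{\rm mix}/2\rfloor)\le1-A^{-1}. \tag{4}$$

The last inequality rules out cutoff, which would force its left-hand side to tend to one. We can also fix the map and let the noise vanish.

THEOREM 2. *In the continuous model, let $\lambda=n\lambda^0$. There is $b$ such that, for almost every $\lambda^0$ in the unit simplex and all sufficiently large $n$, both $t_{\rm mix}$ and $t_{\rm dis}$ lie between $n^\gamma(\ln n)^{-b}$ and $n^\gamma(\ln n)^b$.*

For example, if the order of $d$ blocks is reversed, then $r=d-1$. For $d=3,4,5,6$ the mixing time is of order $n^{4/3}$, $n^{10/9}$, $n$ and $n^{14/15}$, while the noise alone needs time of order $n^2$.

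The proof reduces the chain to a question about the return times $h_\alpha$ of $T$ to an interval of length about $n^{1/3}$. How large must the integers $p_\alpha$ be for the sums $\sum p_\alpha h_\alpha$ to take all values up to $\max h_\alpha$? In Section 2 we state the properties of the return times that we need and deduce the theorems from three lemmas. The upper and lower bounds are proved in Sections 3 and 4. In Section 5 we show that these properties are typical. Sections A.1 and A.2 contain two auxiliary proofs, and Section A.3 deals with noise on the circle.

Ashwin, Nicol and Kirkby [3] found numerically that permuting pieces of an interval accelerates diffusion. Wang and Christov [20] studied the dependence on the size of the noise by simulation and a scaling argument, and Lester, Le Borgne and Heyman [16] recently described the process as coarsening. To our knowledge, the exponent (3) has been neither proved nor predicted. Evidence of cutoff is reported in [20] for the decay of one fixed initial profile. Our theorems concern the worst initial state and typical lengths, and do not address that situation.

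Chatterjee and Diaconis [6] asked which bijections speed up a Markov chain, and showed that a uniformly random one gives a logarithmic mixing time. The same order holds for a class of Bernoulli maps [12]. These results rely on expansion, which a bounded number of cuts cannot provide. An interval exchange is never mixing [13], although it is typically weakly mixing [4]. For regular flows and maps, weak mixing enhances dissipation [7, 11], but those criteria do not identify the rate here. The closest quantitative results that we know are those of Angel, Peres and Wilson [2] and of Feng and Gerencsér [10], on chains with a drift and a few long edges. Diophantine approximation also produces fractional exponents there.

**2. Proof of the main theorems.** Put

$$H=n^{2/3},\qquad L=n^{1/3},\qquad t_*=H^{1+2/r}=n^\gamma .$$

We first explain these scales informally. In $t$ steps the noise moves a point by about $\sqrt t$, while an orbit of length $t$ passes within about $n/t$ of a discontinuity. The two distances agree, and equal $L$, when $t=H$. (Dolgopyat and Koralov [9] use this balance to estimate a hitting time for a noisy rotation.) Thus, about once in $H$ steps, the noise decides on which side of a discontinuity the trajectory passes. These decisions act like a random walk on a lattice of rank $r$. At time $t$ the distribution should therefore occupy about $(t/H)^{r/2}$ intervals of length $L$, and these can cover $I$ when $t\approx t_*$.

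Let $K\ge2$. We call $T$ *$K$-regular* if there are an interval $J\subset I$ with left endpoint $0$, a partition of $J$ into intervals $J_\alpha$, and a vector $h\in\mathbb N^d$ with the following properties. We write $Q_{\alpha,j}=T^jJ_\alpha$ and $\bar h=\max h_\alpha$. In the lattice model, all endpoints are required to be integers.

(R1) The *floors* $Q_{\alpha,j}$, $0\le j<h_\alpha$, are intervals which partition $I$, and each lies in a block. Moreover, $Q_{\alpha,h_\alpha}\subset J$, $L/K\le|J_\alpha|\le KL$ and $H/K\le h_\alpha\le KH$.

(R2) $T^j$ is a translation on $J$ for $0\le j\le H/K$.

(R3) If floors $Q_{\alpha,j}$ and $Q_{\beta,j'}$ are adjacent, then $j-j'=p\cdot h$ for some $p\in\mathbb Z^d$ with $|p|_1\le K$.

(R4) Every integer in $[0,\bar h]$ equals $p\cdot h$ for some $p\in\mathbb Z^d$ with $|p|_1\le KH^{1/r}$.

(R5) Some $m\in\mathbb Z^d\setminus\mathbb Rh$ lies within distance $KH^{-1/r}$ of the line $\mathbb Rh$.

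The floors with a given $\alpha$ form a *tower*, and $j$ is the *level*. The following lemma is proved in Section 5.

LEMMA 2.1. *There are $c,C_0>0$ such that, for $n\ge K^{C_0}$, the map $T$ is $K$-regular with probability at least $1-C_0K^{-c}$. In the continuous model, one exceptional set of vectors $\lambda/n$ serves for all such $n$ in an interval $[2^i,2^{i+1})$.*

In the rest of this section and in Sections 3 and 4, $T$ is $K$-regular. The letter $C$ denotes constants bounded by $K^b$, where $b$ depends only on the rows and on $c_0$. The same applies to implied constants. We assume that $n$ exceeds a sufficiently large fixed power of $K$. Let $p_t(x,\cdot)$ be the density of $X_t$ given $X_0=x$, and let $\|\cdot\|$ be the $L^2$ norm.

LEMMA 2.2. (a) *We have $t_{\rm dis}\le Ct_*$.*

(b) *For all $x$ and $1\le t\le t_*$, we have $n\|p_{t+1}(x,\cdot)-1/n\|^2\le C(t_*/t)^d$.*

LEMMA 2.3. *Both $t_{\rm mix}$ and $t_{\rm dis}$ are at least $t_*/C$.*

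PROOF OF THEOREMS 1 AND 2. Lemma 2.2 gives $D(\lfloor t_*\rfloor+1+jt_{\rm dis})\le C2^{-j}$. Hence $t_{\rm mix}\le Ct_*$.

Let $t=\lfloor t_{\rm mix}/2\rfloor$ and $q=np_t(x,\cdot)$, and write $\mathbf E$ for the average over $I$. Then $\mathbf Eq=1$. Since $L^2$ norms do not increase, Lemmas 2.2(b) and 2.3 give $\mathbf Eq^2\le C$. By the Cauchy–Schwarz inequality,

$$\mathbf E\min(q,1)\ge\mathbf E\frac q{1+q}\ge\frac1{\mathbf E[q(1+q)]}\ge\frac1C .$$

Thus $D(t)\le1-1/C$. We have proved (4) for every $K$-regular map, with $A$ a fixed power of $K$.

Theorem 1 follows from Lemma 2.1 on taking $C_0K^{-c}\le\eta$. For Theorem 2, take $K=i^{2/c}$ when $n\in[2^i,2^{i+1})$ and apply the Borel–Cantelli lemma. $\square$

**3. Estimate on the mixing time from above.** Here we prove Lemma 2.2. We show that the evolving density is described, up to errors controlled by the dissipation, by one function of time. This function is almost invariant under the shifts by $h_\alpha$. The outcome is a space-time Poincaré inequality, in the spirit of [1]. Part (b) adapts the moderate growth argument of [8].

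Let $S$ be the operator with kernel $k$. Given a complex function $f_0\in L^2$, put

$$g_s=f_s\circ T^{-1},\qquad f_{s+1}=Sg_s,\qquad N(s)=\|f_s\|^2,$$

$$\mathcal E_s(Q)=\int_Q\int_Ik(x,y)|g_s(x)-g_s(y)|^2\,dy\,dx .$$

We need three elementary inequalities. For every interval $Q\subset I$ with $|Q|\ge1$, and every Lipschitz function $\psi$ vanishing outside $Q$,

$$\sum_{s\ge t}\mathcal E_s(I)\le CN(t), \tag{5}$$

$$\inf_a\int_Q|g_s-a|^2\le C|Q|^2\mathcal E_s(Q), \tag{6}$$

$$\Big|\int(f_{s+1}-g_s)\psi\Big|^2\le C|Q|\operatorname{Lip}(\psi)^2\mathcal E_s(Q). \tag{7}$$

To get (5), partition $I$ into cells with lengths in $[1/2,1]$, using unit cells in the lattice model. Keeping only pairs of points in the same cell, we find

$$2(g,(1+S)g)=\iint k(x,y)|g(x)+g(y)|^2\ge c_0\|g\|^2.$$

Hence $1-S^2\ge\frac{c_0}2(1-S)$, that is, $N(s)-N(s+1)\ge\frac{c_0}4\mathcal E_s(I)$. Inequality (6) follows from the lower bound in (2) by chaining along consecutive sites, or along equal subintervals of length between $1/4$ and $1/2$. The integral in (7) equals

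$$-\tfrac12\iint k(x,y)(g_s(x)-g_s(y))(\psi(x)-\psi(y)).$$

Only pairs with a point in $Q$ contribute, so (7) follows from the Cauchy–Schwarz inequality and the upper bound in (2).

By the *tent* on an interval $Q$ we mean the multiple of $\operatorname{dist}(x,\mathbb R\setminus Q)$ with integral one. Let $\varphi$ and $\varphi_{\alpha,j}$ be the tents on $J$ and on $Q_{\alpha,j}$, $0\le j\le h_\alpha$. They are bounded by $C/L$ and have Lipschitz constants at most $C/L^2$. Define

$$F(s)=\int f_s\varphi,\qquad F_{\alpha,j}(s)=\int f_s\varphi_{\alpha,j}.$$

For a sequence $G$, write $\|G\|_t^2=\sum_{s\ge t}|G(s)|^2$. Let $\rho$ be the function equal to $h_\alpha-j$ on the floor $Q_{\alpha,j}$.

LEMMA 3.1. *The following estimates hold for all $t\ge0$.*

(a) *$\|F_{\alpha,j}-F(\cdot+h_\alpha-j)\|_t^2\le CN(t)/L$ for $0\le j\le h_\alpha$.*

(b) *If $p\in\mathbb Z^d$ and $|p|_1\le R$, then $\|F(\cdot+p\cdot h)-F\|_{t+R\bar h}^2\le CR^2N(t)/L$.*

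(c) *$\sum_{s\ge t}\int|f_s(x)-F(s+\rho(x))|^2dx\le CHN(t)$.*

PROOF. Let $\psi_0$ be one of our tents, on an interval $Q_0$. Suppose that $T,\dots,T^i$ are translations on $Q_0$, that $i\le\bar h$, and that the images $Q_1,\dots,Q_i$ are disjoint. Put $\psi_j=\psi_0\circ T^{-j}$. Since $\int f_s\psi_{j-1}=\int g_s\psi_j$, inequality (7) gives

$$\Big|\int f_{s+i}\psi_i-\int f_s\psi_0\Big|^2\le CHL^{-3}\sum_{j=1}^i\mathcal E_{s+j-1}(Q_j).$$

Summing over $s$ and using disjointness, (5) and $H=L^2$, we obtain

$$\sum_{s\ge t}\Big|\int f_{s+i}\psi_i-\int f_s\psi_0\Big|^2\le CN(t)/L. \tag{8}$$

Now let $l\in\{0,h_\alpha\}$, so that $Q_{\alpha,l}\subset J$. For $1\le j<H/K$, the sets $T^jJ$ are disjoint intervals by (R1) and (R2). Use (8) to move both $\varphi_{\alpha,l}$ and $\varphi$ forward by $j-1$ steps. This replaces $F_{\alpha,l}(s)-F(s)$ by the integral of $g_{s+j-1}$ against $(\varphi_{\alpha,l}-\varphi)\circ T^{-j}$. The latter function is supported in $T^jJ$, has zero mean, and has squared norm at most $C/L$. By (6),

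$$\|F_{\alpha,l}-F\|_t^2\le CN(t)/L+CL\sum_{s\ge t}\mathcal E_s(T^jJ).$$

Averaging over $j$ yields

$$\|F_{\alpha,l}-F\|_t^2\le CN(t)/L. \tag{9}$$

Part (a) follows from (8) and from (9) with $l=h_\alpha$. Combining the case $j=0$ of (a) with the case $l=0$ of (9), we get $\|F(\cdot+h_\alpha)-F\|_t^2\le CN(t)/L$. The triangle inequality now gives (b).

Finally, (6) implies

$$\int_{Q_{\alpha,j}}|f_s-F_{\alpha,j}(s)|^2=\int_{Q_{\alpha,j+1}}\Big|g_s-\int g_s\varphi_{\alpha,j+1}\Big|^2\le CL^2\mathcal E_s(Q_{\alpha,j+1}).$$

The images of the floors partition $I$, so the sum over all floors and all $s\ge t$ is at most $CHN(t)$. There are at most $CH$ floors, each of length at most $CL$. Therefore (c) follows from (a). $\square$

PROOF OF LEMMA 2.2. Let $M=\lceil KH^{1/r}\rceil$, so that $t_*\le M^2H\le Ct_*$.

(a) Let $f_0$ have zero mean and put $t'=t+M\bar h$. By (R4) and Lemma 3.1(b), we have $\|F(\cdot+j)-F\|_{t'}^2\le CM^2N(t)/L$ for $0\le j\le\bar h$. Since $n=LH$, Lemma 3.1(c) gives

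$$\sum_{s\ge t'}N(s)\le\sum_{s\ge t'}\int|f_s(x)-F(s)|^2dx\le CM^2HN(t).$$

As $N$ is nonincreasing, it drops to $N(t)/4$ within $Ct_*$ steps.

(b) Take $f_0=p_1(x,\cdot)-1/n$. Then $N(0)\le C$ and $\int|f_s|\le2$. For integers $R\ge1$, let

$$B_R=\{p\cdot h:\ p\in\mathbb Z^d,\ |p|_1\le R\}.$$

Fix a letter $\alpha$. By (R4), $B_{2M}$ contains all the integers in $[0,Mh_\alpha)$. If $R\le M$, the ball of radius $2M$ in $\mathbb Z^d$ is covered by $C(M/R)^d$ translates of the ball of radius $R$. Hence

$$|B_R|\ge C^{-1}MH(R/M)^d,\qquad 1\le R\le M. \tag{10}$$

Write each $v\in B_R$ as $v=q_vh_\alpha+(h_\alpha-j_v)$ with $0\le j_v<h_\alpha$, and put

$$G(s)=\frac1{|B_R|}\sum_{v\in B_R}F_{\alpha,j_v}(s+q_vh_\alpha).$$

Let $t'=t+(R+1)\bar h$. Parts (a) and (b) of Lemma 3.1 give $\|F-G\|_{t'}^2\le CR^2N(t)/L$.

The pairs $(q_v,j_v)$ are distinct and $|q_v|\le CR$. Also, $\sum_{j<h_\alpha}|F_{\alpha,j}(s)|\le C/L$ for every $s$, because the floors are disjoint. By (10),

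$$|G(s)|\le\frac{CR}{L|B_R|}\le\frac Cn\Big(\frac MR\Big)^d.$$

Using Lemma 3.1(c), we conclude that for every integer $u\ge1$,

$$uN(t'+u)\le\sum_{s=t'}^{t'+u-1}N(s)\le CR^2HN(t)+\frac{Cu}n\Big(\frac MR\Big)^{2d}.$$

Choose $u$ to be a suitable multiple of $R^2H$. We obtain an integer $u_R\le CR^2H$ such that, for all $t$,

$$nN(t+u_R)\le2^{-2d-1}nN(t)+C(M/R)^{2d}. \tag{11}$$

Since $r<d$, we have $nN(0)\le Cn\le CM^{2d}$. Apply (11) successively with $R=1,2,4,\dots$, and put $t_j=u_1+u_2+u_4+\dots+u_{2^j}\le C4^jH$. Induction gives $nN(t_j)\le C(M/2^j)^{2d}$ whenever $2^j\le M$, with $C$ independent of $j$.

Given $t\le t_*$, take the largest such $j$ with $t_j\le t$, or use the bound on $N(0)$ if there is none. This gives $nN(t)\le C(t_*/t)^d$. $\square$

**4. Estimate on the mixing time from below.** Here we prove Lemma 2.3. Property (R5) provides a frequency at which all the return times are almost resonant, as in Veech's criterion for eigenvalues [19]. We turn it into a function which decays slowly under the chain.

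Put $\varepsilon=H^{-1/r}$, so that $t_*=H/\varepsilon^2$, and let $e(x)=\exp(2\pi ix)$. With $m$ as in (R5), define

$$\theta_\alpha=m_\alpha/h_\alpha,\qquad\theta=\frac1n\sum_\alpha|J_\alpha|h_\alpha\theta_\alpha .$$

Since $\sum|J_\alpha|h_\alpha=n$, we have

$$|\theta_\alpha-\theta|\le C\varepsilon/H,\qquad\sum_\alpha|J_\alpha|h_\alpha(\theta_\alpha-\theta)=0. \tag{12}$$

No $\theta_\alpha$ is an integer. Otherwise $m-\theta_\alpha h$ would be a nonzero integer vector of norm at most $C\varepsilon<1$.

Let $z=e(\theta_\alpha j)$ on the floor $Q_{\alpha,j}$. Then $\int z=0$. On the whole tower $\alpha$, including its top floor, $z\circ T=e(\theta_\alpha)z$. Let $\Delta(y)=z(y)-z(y-)$ be the jump of $z$ at the common endpoint $y$ of floors $Q_{\alpha,j}$ and $Q_{\beta,j'}$. By (R3) and (12),

$$\theta_\alpha j-\theta_\beta j'=\theta\,p\cdot h+O(\varepsilon)=p\cdot m+O(\varepsilon).$$

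Therefore $|\Delta(y)|\le C\varepsilon$. The next lemma smooths out these jumps.

LEMMA 4.1. *Let $\zeta=z\circ T-e(\theta)z$. There is a function $w$ with $|w|\le1$ and $|w-z|\le C\varepsilon$ such that, for every $f_0$ and $s$,*

$$\Big|\int f_{s+1}w-e(\theta)\int f_sw-\int f_s\zeta\Big|\le C\varepsilon\sqrt{L\mathcal E_s(I)}.$$

PROOF. Call a floor exceptional if it is the lowest or the highest in its tower, or if its left endpoint is the left endpoint of a block. Each tower has at most $d+2$ exceptional floors. If $y$ is the left endpoint of a floor, put $W(y)=\kappa\sqrt l$. Here $l$ is the number of levels to the nearest exceptional floor of the same tower, and $\kappa=K^{-3/2}/4$. Then

$$W(y)\le\frac L{4K},\qquad\sum_y\frac1{1+W(y)}\le CL. \tag{16}$$

Let $\sigma_{y,W}(x)=\frac12\operatorname{sgn}(x-y)(1-|x-y|/W)_+$, with $\operatorname{sgn}0=1$, and put

$$w=z-\sum_y\Delta(y)\sigma_{y,W(y)}.$$

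Here and below, terms with $W=0$ are omitted. Thus a jump at $y$ is replaced by linear interpolation on $[y-W(y),y+W(y)]$. These intervals are disjoint, so the bounds on $|w|$ and $|w-z|$ hold.

By the upper bound in (2) and by (16),

$$\iint k(x,x')|w(x)-w(x')|^2\le C\sum_{l\in\mathbb Z}\big(\operatorname{Var}_{[l,l+1]\cap I}w\big)^2\le C\varepsilon^2L. \tag{17}$$

Hence $|\int(f_{s+1}-g_s)w|\le C\varepsilon\sqrt{L\mathcal E_s(I)}$. It remains to consider $\int g_s(w-e(\theta)w\circ T^{-1})$.

If $W(y)>0$, the two floors which meet at $y$ lie in the same block. Consequently,

$$\sigma_{y,W(y)}\circ T^{-1}=\sigma_{Ty,W(y)},\qquad\Delta(Ty)=e(\theta)\Delta(y)+O(\varepsilon/H). \tag{18}$$

It follows that

$$w-e(\theta)w\circ T^{-1}=\zeta\circ T^{-1}+\sum_y\xi_y,\qquad\xi_y=e(\theta)\Delta(y)\sigma_{Ty,W(y)}-\Delta(Ty)\sigma_{Ty,W(Ty)},$$

where $y$ runs over the left endpoints of all floors other than the highest ones.

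Let $\overline W=\max(W(y),W(Ty))$. We claim that $|\xi_y|\le C\varepsilon(1+\overline W)^{-2}$. This is clear if $\overline W\le1$. Otherwise both widths are positive and differ by at most $1/\overline W$. The two functions $\sigma$ then differ by at most $\overline W^{-2}$, and the claim follows from (18), because $\overline W^2\le H$.

The function $\xi_y$ is odd about $Ty$, so it has zero mean in both models. It is supported in the interval $U_y$ with center $Ty$ and radius $1+\overline W$. By (6),

$$\Big|\int g_s\xi_y\Big|\le C\varepsilon(1+\overline W)^{-1/2}\mathcal E_s(U_y)^{1/2}.$$

The intervals $U_y$ are disjoint and lie in $I$. Summing over $y$ with the Cauchy–Schwarz inequality and (16) finishes the proof. $\square$

PROOF OF LEMMA 2.3. Take $f_0=\bar z$. Then $N(0)=n$, $|f_s|\le1$ and $|F|\le1$. Let $t\le t_*$. Since $\varepsilon^2Lt=nt/t_*$, Lemma 4.1 and (5) give

$$\Big|e(-\theta t)\int f_tw-n\Big|\le Cn\big(\varepsilon+\sqrt{t/t_*}\big)+\Big|\sum_{s<t}e(-\theta s)\int f_s\zeta\Big|. \tag{19}$$

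On the tower $\alpha$ we have $z=e(-\theta_\alpha\rho)$. Thus, by (12),

$$\zeta=2\pi i\,e(\theta)(\theta_\alpha-\theta)e(-\theta\rho)+O(\varepsilon^2/H).$$

The remainder contributes at most $Cnt/t_*$ to the sum in (19). In the main term, replace $f_s$ by $F(s+\rho)$. By Lemma 3.1(c), the error is at most

$$C(\varepsilon/H)\sqrt{nt}\,\sqrt{Hn}=Cn\sqrt{t/t_*}.$$

What is left is a constant multiple of

$$\sum_\alpha|J_\alpha|(\theta_\alpha-\theta)\sum_{j=1}^{h_\alpha}\ \sum_{s<t}e(-\theta(s+j))F(s+j).$$

The innermost sum equals $\sum_{s<t}e(-\theta s)F(s)+O(H)$. The part which does not depend on $j$ cancels by the identity in (12). The rest is $O(\varepsilon LH)=O(\varepsilon n)$.

Therefore $|\int f_tw|\ge0.9n$ for $t\le t_*/C$. This gives $\|f_t\|\ge0.9\|f_0\|$, so $t_{\rm dis}>t$. Since $\int z=0$, we also have

$$0.9n\le\Big|\int\bar z(x)\Big(\mathbb E_xw(X_t)-\frac1n\int w\Big)dx\Big|\le2nD(t).$$

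Thus $t_{\rm mix}>t$. $\square$

**5. Distribution of the return times.** Here we prove Lemma 2.1. In this section and in Sections A.1 and A.2, constants depend only on the rows.

We recall Rauzy induction (see [18, 5, 17]). Compare the lengths of the last letters of the two rows. The longer one, $\alpha$, is the winner, and the other, $\beta$, is the loser. Replace $\lambda_\alpha$ by $\lambda_\alpha-\lambda_\beta$. In the row where $\beta$ is last, move it to the position just after $\alpha$. The new rows are irreducible, and the new exchange is the first return map to an initial subinterval.

A finite sequence of steps is called a path. A path $\omega$ determines a nonnegative matrix $B_\omega\in SL(d,\mathbb Z)$, and $\lambda$ follows $\omega$ exactly when $\lambda=B_\omega^{\top}\lambda^\omega$ with $\lambda^\omega$ positive. The resulting exchange has lengths $\lambda^\omega$. Its return times and its antisymmetric matrix are

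$$h^\omega=B_\omega\mathbf 1,\qquad\Omega^\omega=B_\omega\Omega B_\omega^{\top}. \tag{20}$$

Each step adds $h_\alpha$ to $h_\beta$. The floors over the new blocks partition $I$, and each lies in an original block determined by $\omega$. In the continuous model, the probability of following $\omega$ is

$$\mathbb P(\omega)=\prod_\alpha(h^\omega_\alpha)^{-1}. \tag{21}$$

We use two further known facts.

(F1) From every irreducible pair of rows there starts a path whose matrix has positive entries ([17], Section 1.2).

(F2) There is $C_1>1$ with the following property. Conditionally on following any path $\omega'$, with probability at least $1/C_1$ the vector $\lambda$ follows an extension $\omega$ of $\omega'$ such that $\max h^\omega\le C_1\min\{\min h^\omega,\max h^{\omega'}\}$. This is due to Kerckhoff [15]; the form stated here is Theorem A.2 of [5].

The main point is that $h^\omega$ is spread out among integer vectors, although it starts from the fixed vector $\mathbf 1$. We prove this by an integer version of Veech's zippered rectangles [18]. An extra letter is needed because $\mathbf 1$ need not belong to $\operatorname{Im}\Omega$.

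LEMMA 5.1. *To each path $\omega$ one can assign a pair of rows in the alphabet $\mathcal A\cup\{*\}$ and a vector $\tau\in\mathbb Z^d$, so that different paths get different data. Erasing $*$ gives the rows at the end of $\omega$, and*

$$h^\omega=\mathbf e-\Omega^\omega\tau,\qquad|\tau|_\infty\le1+\max h^\omega. \tag{22}$$

*Here $\mathbf e_\alpha=1$ if $\alpha$ precedes $*$ in the top row, and $\mathbf e_\alpha=0$ otherwise.*

PROOF. Initially, put $*$ at the end of the top row and at the beginning of the bottom row. Set $\tau_*=-1$ and $\tau_\alpha=0$ for $\alpha\in\mathcal A$.

Perform the steps of $\omega$ on the enlarged rows. If $*$ is last in the top row before one of them, first insert a step in which $*$ loses. After that $*$ is not last, because the rows without $*$ end in different letters. At every step with winner $\alpha$ and loser $\beta$, replace $\tau_\alpha$ by $\tau_\alpha-\tau_\beta$. The letter $*$ never wins and remains first in the bottom row, so $\tau_*=-1$ throughout.

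For a letter $\delta$, let $a^+_\delta$ and $a^-_\delta$ be the sums of $\tau$ over the letters preceding $\delta$ in the top and bottom rows. Let $\Sigma$ be the sum over all letters. We claim that $a^+_\delta\ge0$ for all $\delta$, and that

$$a^-_\delta\le-1,\qquad h_\delta=a^+_\delta-a^-_\delta\qquad(\delta\in\mathcal A). \tag{23}$$

This holds initially. Suppose that the winner $\alpha$ is last in the top row. Then $\Sigma=a^+_\alpha+\tau_\alpha=a^-_\beta+\tau_\beta$. The only one of the sums $a^\pm_\delta$ which changes is $a^-_\beta$, and it becomes

$$a^-_\alpha+\tau_\alpha-\tau_\beta=a^-_\beta-h_\alpha .$$

The new value of $\Sigma$ is the old value of $a^-_\beta$, which is negative. If the winner is last in the bottom row, then in the same way only $a^+_\beta$ changes, and it becomes $a^+_\beta+h_\alpha$. The new value of $\Sigma$ is the old value of $a^+_\beta$, which is nonnegative. This proves the claim.

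The identity in (23) is the identity in (22). Moreover, $|a^\pm_\delta|\le h_\delta$ for $\delta\in\mathcal A$. Each $\alpha\in\mathcal A$ is followed by another letter of $\mathcal A$ in at least one row, possibly with $*$ in between. Subtracting the two corresponding sums, which have the same sign, gives the bound on $\tau_\alpha$.

Finally, the sign of $\Sigma$ shows which row won the last step. The winner is the last letter of that row, and the loser follows it in the other row. So the step can be undone uniquely. The initial data never recur, since $\sum_\delta(a^+_\delta-a^-_\delta)$ increases at each step. Hence the final data determine $\omega$. $\square$

Let $R(h)$ be the covering radius of the lattice $\mathbb Z^d\cap h^\perp$ in the hyperplane $h^\perp$. The next two lemmas are proved in Sections A.1 and A.2.

LEMMA 5.2. *Let $\lambda$ follow $\omega$ and let $h=h^\omega$. The levels of two adjacent floors differ by $p\cdot h$, where $p\in\mathbb Z^d$ and $|p|_1\le3\max h/\min h$.*

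LEMMA 5.3. (a) *For $h=h^\omega$, some $m\in\mathbb Z^d\setminus\mathbb Rh$ lies within $C|h|^{-1/r}$ of $\mathbb Rh$.*

(b) *Let $K_0\ge2$ and $H_0\ge1$. The sum of $\mathbb P(\omega)$ over the paths with*

$$h^\omega\in[H_0,K_0H_0]^d,\qquad R(h^\omega)>CK_0^{d^2}H_0^{1/r}$$

*is at most $C/K_0$.*

PROOF OF LEMMA 2.1. Consider first the continuous model. Let $K_0\ge2$ and $n\in[2^i,2^{i+1})$, and put

$$H_0=2^{2i/3}K_0^{-d^2-1}.$$

We assume that $n$ exceeds a large power of $K_0$, so that $H_0>1$. For each irreducible pair of rows, fix a path as in (F1). Let $\omega^+$ denote $\omega$ followed by the fixed path which starts at its end, and let $\omega^{++}=(\omega^+)^+$. Call $\omega$ *suitable* if

$$H_0\le\max h^\omega\le C_1\min h^\omega,\qquad\max h^{\omega^{++}}\le K_0H_0.$$

By (F2) and (21), after any path there is a conditional probability at least $c_1>0$ of reaching a path $\omega$ with $\max h^\omega\le C_1\min h^\omega$, and then $\omega^{++}$, while $\max h$ grows by at most a constant factor $C_2\ge1$. Begin such a trial at the first time when $\max h\ge H_0(4C_2)^j$, for each $j\ge0$ with $(4C_2)^{j+1}\le K_0$. One step at most doubles $\max h$, so each trial is decided by the time the next one begins. Therefore, with probability at least $1-CK_0^{-c}$, the vector $\lambda$ follows $\omega^{++}$ for some suitable $\omega$.

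For suitable $\omega$, the vector $h=h^{\omega^+}$ lies in $[H_0,K_0H_0]^d$. By Lemma 5.3(b), after discarding probability $C/K_0$ we may assume that

$$R(h)\le CK_0^{d^2}H_0^{1/r}. \tag{24}$$

Let $\mathcal G$ be the family of the remaining paths $\omega^{++}$, from which we remove those that extend another member. The corresponding events are disjoint, and their total probability is at least $1-CK_0^{-c}$.

Let $\lambda$, integer or not, follow a path $\omega^{++}\in\mathcal G$. We check (R1)–(R5) for the towers at the end of $\omega^+$, with $K$ a fixed power of $K_0$.

The last fixed path has a positive matrix, so the lengths $|J_\alpha|$ are comparable to each other. Together with $\sum|J_\alpha|h_\alpha=n$, this gives (R1). The preceding fixed path also has a positive matrix, so every $\lambda^\omega_\alpha$ is at least $|J|$. Thus $J$ lies in the first block at the end of $\omega$, whose tower has height at least $H_0/C_1$. This gives (R2). Properties (R3) and (R5) follow from Lemmas 5.2 and 5.3(a).

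By (20), $h$ is a primitive integer vector. Hence, for each integer $v$, the hyperplane $h\cdot x=v$ contains an integer point within $R(h)$ of $vh/|h|^2$. So (24) implies (R4). The family $\mathcal G$ depends on $n$ only through $i$, and the lemma is proved for the continuous model.

For the lattice model, take a path in $\mathcal G$ and let $h'$ be its vector of return times. It is the image of $h$ under one of finitely many unimodular matrices, so $R'=R(h')$ also satisfies (24). Since $r\ge2$, our choice of $H_0$ gives

$$R'|h'|_1/n\le CK_0^{d^2+1}H_0^{3/2}/n\le C/K_0. \tag{25}$$

The integer vectors $\lambda$ with sum $n$ which follow this path correspond to the positive integer solutions of $h'\cdot x=n$. In this hyperplane, the Voronoi cells of the integer points have volume $|h'|$. The cells of the positive integer points cover the simplex on which all coordinates exceed $R'$. Thus the number of solutions is at least

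$$\frac{(n-R'|h'|_1)_+^{d-1}}{(d-1)!\,\prod_\alpha h'_\alpha}.$$

There are at most $n^{d-1}/(d-1)!$ length vectors in all. By (21) and (25), the probability of the path in the lattice model is at least $1-C/K_0$ times its probability in the continuous model. Summing over $\mathcal G$ completes the proof. $\square$

## APPENDIX

**A.1. Adjacent floors.**

PROOF OF LEMMA 5.2. As $\lambda$ varies in the cone of vectors following $\omega$, the floors move continuously and remain disjoint and nondegenerate. Their order therefore does not change, and we may assume that the $\lambda_\alpha$ are rationally independent.

Let $U$ and $U'$ be the sets of nonzero left endpoints of the intervals $I_\alpha$ and $TI_\alpha$, respectively. Irreducibility gives $T^{-1}0\in U$ and $T0\in U'$. By Keane's theorem [14], $T^jU'\cap U=\varnothing$ for all $j\ge0$.

Let $y>0$ be the left endpoint of $Q_{\alpha,j}$. Let $y'<y$ be very close to $y$, and let $j'$ be its level. By Keane's theorem, at least one of the following two cases occurs.

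Suppose that $T^{-l}y\notin U'$ for all $l\ge0$. Then $T^{-j}$ is a translation near $y$, and $T^{-j}y$ is a nonzero point of the base interval $J$. Hence $T^{-j}y'\in J$. So $j-j'$ is a sum of return times, possibly empty, and this sum is at most $\max h$.

Suppose that $T^ly\notin U$ for all $l\ge0$. In the same way, $T^{h_\alpha-j}y'\in J$. So $j'+h_\alpha-j$ is a sum of return times, and this sum is at most $2\max h$.

In either case, the sum has at most $2\max h/\min h$ terms. $\square$

**A.2. Diophantine estimates.**

PROOF OF LEMMA 5.3. Let $h=h^\omega$. By (20) and (22), the space

$$V=\operatorname{Im}\Omega^\omega+\mathbb R\mathbf e=B_\omega(\operatorname{Im}\Omega+\mathbb R\mathbf 1)$$

has dimension $r+1$ and belongs to a finite list of rational subspaces. The vector $h$ is primitive in the lattice $\Gamma=V\cap\mathbb Z^d$. The orthogonal projection of $\Gamma$ along $h$ is therefore a lattice of rank $r$ and covolume at most $C/|h|$. Minkowski's first theorem gives (a).

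Let $\Gamma^*\subset V$ be the dual lattice of $\Gamma$. It is the orthogonal projection of $\mathbb Z^d$ onto $V$, and each $p\in\Gamma^*$ has a preimage in $\mathbb Z^d$ of norm at most $C|p|$. The lattice $\Lambda=\Gamma^*\cap h^\perp$ has rank $r$ and covolume at most $C|h|$. Put

$$Y=K_0^{-d}H_0^{1/r},\qquad Z=K_0H_0.$$

Suppose that $h\in[H_0,Z]^d$ and that $\Lambda$ has no nonzero vector of norm at most $Y$. By Minkowski's second theorem, it contains $r$ independent vectors of norm at most

$$CZ/Y^{r-1}\le CK_0^{d^2}H_0^{1/r}.$$

Their preimages, together with a fixed basis of $\mathbb Z^d\cap V^\perp$, are $d-1$ independent vectors in $\mathbb Z^d\cap h^\perp$. Hence $R(h)\le CK_0^{d^2}H_0^{1/r}$.

It remains to count the paths with $\max h\le Z$ for which $p\cdot h=0$ for some $p\in\Gamma^*$ with $0<|p|\le Y$. Fix the enlarged rows of Lemma 5.1. The path is then determined by $\tau$, and $|\tau|\le CZ$. The relation takes the form

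$$q\cdot\tau=p\cdot\mathbf e,\qquad q=(\Omega^\omega)^{\top}p. \tag{26}$$

Since $\mathbf e$ and the columns of $\Omega^\omega$ lie in $\Gamma$ and span $V$, the pair $(q,p\cdot\mathbf e)$ is integral and determines $p$. It is nonzero and has norm at most $CY$. In particular, (26) has no solutions if $q=0$.

Let $q\ne0$ and let $l$ be the greatest common divisor of its entries. Solutions exist only if $l$ divides $p\cdot\mathbf e$, and then they form a coset of $\mathbb Z^d\cap q^\perp$. This lattice has covolume $|q|/l$ and contains $d-1$ independent vectors of norm at most $C|q|\le CZ$. So there are at most $CZ^{d-1}l/|q|$ solutions with $|\tau|\le CZ$.

The vector $q$ belongs to $\mathbb Z^d\cap\operatorname{Im}\Omega^\omega$, which has rank $r+1$ or $r$. In the first case $q$ determines $p$, and

$$\sum_q\frac l{|q|}\le C\sum_{l\ge1}(Y/l)^r\le CY^r.$$

In the second case, for each $q$ there are at most $CY/l$ admissible values of $p\cdot\mathbf e$, and $\sum_qY/|q|\le CY^r$. Both estimates use $r\ge2$.

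Thus the number of paths in question is at most $CZ^{d-1}Y^r$. By (21), each of those with $\min h\ge H_0$ has probability at most $H_0^{-d}$. Their total probability is at most $CK_0^{d-1-dr}\le C/K_0$. $\square$

**A.3. The case of periodic noise.** Suppose that the noise acts on the circle $\mathbb R/n\mathbb Z$, so that $|x-y|$ in (2) is replaced by the distance on the circle.

THEOREM 3. *Theorems 1 and 2 remain true for periodic noise if either of the following conditions holds:*

(i) *$r\ge4$;*

(ii) *in the top row, the last letter of the bottom row immediately precedes the first letter of the bottom row.*

Condition (ii) describes the maps obtained by cutting the circle at $0$ and at $d-2$ other points, permuting the arcs, and rotating the result.

PROOF. Section 5 does not involve the noise. Section 3 is unchanged, since the tents are Lipschitz on the circle. In Section 4, the only change is an additional term $C|z(0)-z(n-)|^2$ in (17).

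Under (i), this term is absorbed because $\varepsilon^2L=H^{1/2-2/r}\ge1$. Under (ii), the common endpoint $y$ of the two blocks satisfies $Ty=0$ and $T(y-)=n-$. Therefore $z(0)-z(n-)=e(\theta)\Delta(y)+O(\varepsilon/H)=O(\varepsilon)$, and the term is absorbed again. $\square$

We make no claim about periodic noise for the remaining permutations with $r\le3$.

## REFERENCES

[1] Albritton, D., Armstrong, S., Mourrat, J.-C. and Novack, M. (2024). Variational methods for the kinetic Fokker–Planck equation. *Anal. PDE* **17**.

[2] Angel, O., Peres, Y. and Wilson, D. B. (2008). Card shuffling and Diophantine approximation. *Ann. Appl. Probab.* **18**.

[3] Ashwin, P., Nicol, M. and Kirkby, N. (2002). Acceleration of one-dimensional mixing by discontinuous mappings. *Physica A* **310**.

[4] Avila, A. and Forni, G. (2007). Weak mixing for interval exchange transformations and translation flows. *Ann. of Math.* **165**.

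[5] Avila, A., Gouëzel, S. and Yoccoz, J.-C. (2006). Exponential mixing for the Teichmüller flow. *Publ. Math. IHÉS* **104**.

[6] Chatterjee, S. and Diaconis, P. (2020). Speeding up Markov chains with deterministic jumps. *Probab. Theory Related Fields* **178**.

[7] Constantin, P., Kiselev, A., Ryzhik, L. and Zlatoš, A. (2008). Diffusion and mixing in fluid flow. *Ann. of Math.* **168**.

[8] Diaconis, P. and Saloff-Coste, L. (1996). Nash inequalities for finite Markov chains. *J. Theoret. Probab.* **9**.

[9] Dolgopyat, D. and Koralov, L. (2008). Averaging of Hamiltonian flows with an ergodic component. *Ann. Probab.* **36**.

[10] Feng, S. and Gerencsér, B. (2024). Mixing on the cycle with constant size perturbation. arXiv:2411.07125.

[11] Feng, Y. and Iyer, G. (2019). Dissipation enhancement by mixing. *Nonlinearity* **32**.

[12] Iyer, G., Lu, E. and Nolen, J. (2024). Using Bernoulli maps to accelerate mixing of a random walk on the torus. *Quart. Appl. Math.* **82**.

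[13] Katok, A. (1980). Interval exchange transformations and some special flows are not mixing. *Israel J. Math.* **35**.

[14] Keane, M. (1975). Interval exchange transformations. *Math. Z.* **141**.

[15] Kerckhoff, S. P. (1985). Simplicial systems for interval exchange maps and measured foliations. *Ergodic Theory Dynam. Systems* **5**.

[16] Lester, D., Le Borgne, T. and Heyman, J. (2026). Cutting, shuffling and diffusion as a coarsening process. arXiv:2610.35979.

[17] Marmi, S., Moussa, P. and Yoccoz, J.-C. (2005). The cohomological equation for Roth-type interval exchange maps. *J. Amer. Math. Soc.* **18**.

[18] Veech, W. A. (1982). Gauss measures for transformations on the space of interval exchange maps. *Ann. of Math.* **115**.

[19] Veech, W. A. (1984). The metric theory of interval exchange transformations. I. Generic spectral properties. *Amer. J. Math.* **106**.

[20] Wang, M. and Christov, I. C. (2018). Cutting and shuffling with diffusion: Evidence for cut-offs in interval exchange maps. *Phys. Rev. E* **98**.
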